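\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[ruled]{algorithm2e}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\conv}{\operatorname{conv}}

\title{Explicit local improvement of estimators that are not generalized Bayes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many estimators in daily use, including those formed after a preliminary test, after variable selection, or under an order restriction, are known to be inadmissible because they are not generalized Bayes. The classical argument does not say which estimator is better, and dominating estimators have been found only in special cases. We give a general construction. For the natural parameter of a continuous exponential family, and for a normal mean with unknown variance under scale equivariance, we show that a rule can be improved by altering it on a compact set if and only if it is not generalized Bayes. The alteration is a finite sum of integrals along polygonal paths, its step size is explicit, and it lowers the risk strictly at every parameter value. We obtain estimators that dominate the preliminary test estimator for any number of restrictions, including one and two, as well as least squares after AIC or BIC, the lasso, isotonic regression, and the maximum likelihood estimator on any closed convex set that is not affine.
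\end{abstract}

\section{Overview}

Analysts routinely let the data decide whether a parameter lies in a linear subspace. A regression coefficient is dropped when its $t$ statistic is small; a submodel is chosen by an information criterion or by the lasso \citep{tibshirani1996}; adjacent treatment means are pooled when they violate an expected ordering. None of the resulting estimators is an analytic function of the data. Admissible estimators of a normal mean are generalized Bayes, and hence analytic \citep{sacks1963,brown1971}, and \citet{berger1978} extended this to exponential families. With known variance, therefore, each of these procedures is dominated by some other estimator. The proofs take limits of Bayes rules and do not reveal that estimator.

The search for it has a long history. The preliminary test estimator goes back to \citet{bancroft1944}. \citet{sclove1972} dominated it when three or more restrictions are tested, by applying Stein shrinkage after a rejection. That device is unavailable for one or two restrictions, which includes the ordinary $t$ test. These cases have been studied at length \citep[see][]{judge1978,magnus2002}, but we know of no dominating estimator for them. For variable selection, \citet{kempthorne1984} showed that one least squares selection rule cannot be dominated by another. \citet{chen2023} improved on selection by stacking when the models are nested and at least three dimensions apart.

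The situation is similar for restricted parameter spaces. \citet{charras1991} established the inadmissibility of broad classes of estimators that take values on the boundary. \citet{shao1996} dominated the maximum likelihood estimator (MLE) of a single nonnegative normal mean. The surveys of \citet{marchand2004} and \citet{vaneeden2006} describe how few explicit improvements are known in higher dimensions.

The work closest to ours is that of \citet{shao1994,shao1996}. In the first of these papers, the positive-part James--Stein estimator is improved by a small oscillating perturbation on a bounded shell. The idea of such a perturbation is theirs. Their constructions are tailored to the estimator at hand, and leave open which rules can be improved in this way.

Our aim is to answer that question and to supply the improvement. We show that being generalized Bayes is the only obstruction. Every other rule violates a moment inequality involving finitely many points, and any such violation can be converted into a dominating estimator by one formula. The construction needs no symmetry and no lower bound on the dimension, and it allows the variance to be unknown. The inequalities we test are of the kind \citet{widder1934} used to characterize Laplace transforms.

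Section \ref{sec:patch} introduces the correction and characterizes when it exists. Section \ref{sec:construction} gives the required inequalities for two large classes of rules. Section \ref{sec:illustrations} applies them to the preliminary $F$ test and to variable selection, and Section \ref{sec:discussion} reviews what has and has not been achieved. Proofs not given in the text are in the Supplementary Material at the end of the paper.

\section{Path-integral corrections}
\label{sec:patch}

\subsection{Introduction}

We treat two models together. In each, a rule is described by a function $d$ of a statistic $Z$ that takes values in an open convex set $\cZ\subseteq\R^p$.

\medskip\noindent
\textit{Model K (known variance).} The observation $Z$ has density $\zeta(\theta)h(z)e^{\theta'z}$ on $\cZ$, where $h$ and $1/h$ are locally bounded. The parameter $\theta$ ranges over an arbitrary nonempty subset $\Theta$ of the natural parameter space. The estimator is $\delta=d(Z)$ and the loss is $|\delta-\theta|^2$. We put
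\[
f_\theta(z)=F_\theta(z)=e^{\theta'z},\qquad D=d.
\]
The leading case is $Z\sim N(\theta,I_p)$, for which $\cZ=\R^p$ and $h(z)=e^{-|z|^2/2}$.

\medskip\noindent
\textit{Model U (unknown variance).} We observe independent $X\sim N(\theta,\sigma^2I_p)$ and $S\sim\sigma^2\chi^2_n$ with $n\ge1$. Here $\Theta$ is a cone, for instance $\R^p$, and the loss is $|\delta-\theta|^2/\sigma^2$. Let $T=(|X|^2+S)^{1/2}$ and $Z=X/T$, so that $\cZ$ is the open unit ball. We consider scale equivariant rules $\delta=Td(Z)$ with $z'd(z)<1$. Their risk depends only on $\theta/\sigma$, so we take $\sigma=1$. With $N=n+p$, we put
\begin{align*}
f_\theta(z)&=\int_0^\infty t^{N-1}e^{t\theta'z-t^2/2}\,dt, & h(z)&=(1-|z|^2)^{n/2-1},\\
F_\theta(z)&=\int_0^\infty t^{N+1}e^{t\theta'z-t^2/2}\,dt, & D(z)&=\frac{N\,d(z)}{1-z'd(z)}.
\end{align*}

Throughout, $d$ is Borel measurable with finite risk $R(\theta,d)$, and both $d$ and $D$ are locally bounded. In Model U we also assume that $d$ is continuous almost everywhere; the other requirements there hold whenever $|\delta|\le|X|$. Note that $f_\theta$ is positive and convex in both models.

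We describe a change $g$ in the rule through a vector field $J$, by setting
\begin{equation}
g=\frac Jh\quad\text{in Model K},\qquad\qquad
g(z)=\frac{1}{h(z)}\Big\{J(z)+\frac{D(z)'J(z)}{N}\,z\Big\}\quad\text{in Model U}.
\label{eq:g}
\end{equation}

\begin{proposition}
\label{prop:risk}
Equation (\ref{eq:g}) is a one-to-one correspondence between square integrable fields $g$ and $J$ with compact support in $\cZ$. For such fields and a constant $\zeta(\theta)>0$,
\begin{equation}
\frac{R(\theta,d+g)-R(\theta,d)}{\zeta(\theta)}
=2\int J'(Df_\theta-\nabla f_\theta)\,dz+\int h|g|^2F_\theta\,dz.
\label{eq:risk}
\end{equation}
\end{proposition}

Let $A\subseteq\cZ$ be nonempty, open and convex. We call the rule \emph{Bayes on $A$} if there is a nonzero measure $\mu$ on the closure $\overline\Theta$ such that
\begin{equation}
m(z):=\int f_\theta(z)\,\mu(d\theta)<\infty\ \text{ on }A,
\qquad D=\nabla\log m\ \text{ a.e.\ on }A.
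\label{eq:bayes}
\end{equation}
For $A=\cZ$ this is the usual notion of a generalized Bayes rule. In Model U the prior is the product of a measure on $\theta/\sigma$ and $d\sigma/\sigma$, as in \citet{maruyama2020}.

To see what (\ref{eq:bayes}) demands, take a scalar normal mean. If $d$ is a posterior mean, then
\[
\exp\int_u^{u+x}d(z)\,dz=\E\big(e^{\theta x}\mid Z=u\big).
\]
The left side makes sense for any rule, so every rule implicitly reports a posterior moment generating function. A rule that equals zero on an interval reports a posterior with no variance, and it contradicts that report as soon as it takes nonzero values elsewhere. We now turn contradictions of this kind into reductions in risk.

\subsection{PATCH estimators}

Take points $x_0=0,x_1,\ldots,x_K\in\R^p$, not necessarily distinct, with convex hull $H$. Take piecewise linear paths $\gamma_k:[0,1]\to H$ from $0$ to $x_k$. Unless stated otherwise, $\gamma_k(s)=sx_k$. Whenever $u+H\subset\cZ$, define
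\[
w_k(u,s):=\exp\int_s^1D\big(u+\gamma_k(r)\big)'\dot\gamma_k(r)\,dr,
\qquad \rho_k(u):=w_k(u,0).
\]
The $\rho_k(u)$ are the moments that the rule reports at $u$.

A \emph{certificate in $A$} consists of such points and paths, real coefficients $c_0,\ldots,c_K$, a number $\tau>0$, and a measurable weight $\kappa:\R^p\to[0,1]$ that is not a.e.\ zero. The weight must vanish outside a compact set $U$ with $U+H\subset A$, and in Model U it must be Lipschitz. We require that, for almost every $u\in U$,
\begin{align}
\sum_kc_kf_\theta(u+x_k)&\ge0\quad\text{for all }\theta\in\Theta,\label{eq:C1}\\
\sum_k(c_k+\tau)\rho_k(u)&\le0.\label{eq:C2}
\end{align}
In words, the rule assigns a negative expectation to a nonnegative function of $\theta$.

Given a certificate, let
\begin{equation}
J(z):=\sum_k(c_k+\tau)\int_0^1\kappa\big(z-\gamma_k(s)\big)\,w_k\big(z-\gamma_k(s),s\big)\,\dot\gamma_k(s)\,ds,
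\label{eq:J}
\end{equation}
where the integrand is zero wherever $\kappa$ is. Let $g$ be given by (\ref{eq:g}), and set
\begin{equation}
\varepsilon:=\frac{\tau}{BW^2},\qquad
W:=\sum_kW_k,\qquad
W_k:=|c_k+\tau|\sup_{u\in U,\,s}w_k(u,s)|\dot\gamma_k(s)|,
\label{eq:eps}
\end{equation}
where
\[
B:=\sup_{U+H}\frac1h\ \ \text{in Model K},\qquad
B:=\big\{n+2\,\mathrm{Lip}(\kappa)\big\}\sup_{U+H}\frac{(1+|D|/N)^2}{h}\ \ \text{in Model U}.
\]
We call $d+\varepsilon g$ the PATCH (\textbf{PAT}h-integral \textbf{CH}ange) estimator. It agrees with $d$ outside the compact set $U+H$.

\begin{theorem}
\label{th:patch}
The PATCH estimator built from any certificate satisfies, for every $\theta\in\Theta$,
\[
R(\theta,d+\varepsilon g)\le R(\theta,d)-\varepsilon\tau\,\zeta(\theta)\int\kappa(u)\sum_kf_\theta(u+x_k)\,du<R(\theta,d).
\]
\end{theorem}

In practice, certificates come from nonnegative exponential polynomials, and the same polynomial serves in both models.

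\begin{proposition}
\label{prop:poly}
Suppose that $\sum_kc_ke^{\theta'x_k}\ge0$ on $\Theta$, and that the set of $u$ with $u+H\subset A$ and $\sum_kc_k\rho_k(u)<0$ has positive measure. Then $\tau$ and $\kappa$ can be chosen to complete a certificate in $A$.
\end{proposition}

The weight $\kappa$ spreads the paths over a set of positive volume. With one parameter and known variance it is not needed, and the whole construction can be checked by hand.

\begin{example}
\label{ex:scalar}
Let $Z\sim N(\theta,1)$ and let $d(z)=z\,1\{|z|>b\}$ be the preliminary test estimator, with $b>0$. Then $d=(\log m)'$ a.e.\ for $m(z)=\exp\{(z^2-b^2)_+/2\}$. Choose $\ell\in(0,b]$. For $j=0,\ldots,4$ put $z_j=b+(j-2)\ell$ and $m_j=m(z_j)$, so that $m_0=m_1=m_2=1<m_3$. Define the coefficients by
\begin{equation}
\sum_{j=0}^4c_jy^j=\{y^2-a(y-1)\}^2,
\label{eq:quartic}
\end{equation}
with $a=m_4/(m_3-1)$. Then $\sum_jc_jm_j=m_4-2a(m_3-1)=-m_4$. Let
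\[
\tau=\frac{m_4}{3+m_3+m_4},\qquad A_j=\sum_{k\ge j}(c_k+\tau)m_k,
\]
so that $A_0=A_5=0$. Finally, let
\[
g(z)=A_j\,e^{\min(z^2,b^2)/2}\quad\text{for }z_{j-1}<z\le z_j,\quad j=1,\ldots,4,
\]
and $g=0$ elsewhere. On the $j$th interval $J=A_j/m$, and $(d-\theta)e^{\theta z}/m$ is the derivative of $-e^{\theta z}/m$. Summation by parts, followed by (\ref{eq:quartic}) with $y=e^{\theta\ell}$, gives
\[
\int J(d-\theta)e^{\theta z}dz=-\sum_j(c_j+\tau)e^{\theta z_j}\le-\tau\sum_je^{\theta z_j}.
\]
By the convexity of $e^{\theta z}$, we also have $\int hg^2e^{\theta z}dz\le\ell e^{b^2/2}(\max_jA_j^2)\sum_je^{\theta z_j}$. It follows from (\ref{eq:risk}) that
\[
d+\frac{\tau e^{-b^2/2}}{\ell\max_jA_j^2}\,g
\]
has strictly smaller risk than $d$ at every $\theta\in\R$.
\end{example}

Our main result is that a certificate exists whenever any local improvement is possible.

\begin{theorem}
\label{th:main}
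Let $A\subseteq\cZ$ be nonempty, open and convex, and in Model U let $0\in A$. The following are equivalent.
\begin{enumerate}
\item[(a)] The rule $d$ is not Bayes on $A$.
\item[(b)] There is a certificate in $A$.
\item[(c)] There is a square integrable $g$, not a.e.\ zero and with compact support in $A$, such that $R(\theta,d+g)\le R(\theta,d)$ for all $\theta\in\Theta$.
\end{enumerate}
\end{theorem}

In both models the function $m$ in (\ref{eq:bayes}) is a Laplace transform, and so it is analytic. Hence a PATCH estimator exists whenever $D$ is not a.e.\ equal to an analytic function. In Model K the change can be confined to any ball, however small, on which analyticity fails. Taking $A=\cZ$ recovers, for locally bounded rules, the necessary condition for admissibility of \citet{sacks1963}, \citet{brown1971} and \citet{berger1978}.

\medskip\noindent
\textbf{Remark 1.} The results extend to the loss $(\delta-\theta)'Q(\delta-\theta)$ for any positive definite $Q$, divided by $\sigma^2$ in Model U. Replacing $g$ by $Q^{-1}g$ leaves the linear term of (\ref{eq:risk}) unchanged, and multiplies the quadratic term by at most $1/\lambda_{\min}(Q)$. It is then enough to multiply $\varepsilon$ by $\lambda_{\min}(Q)$.

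\medskip\noindent
\textbf{Remark 2.} The improvement in Example \ref{ex:scalar} could not have been found by making an unbiased estimate of the risk difference negative at every point. For smooth $g$ with compact support that estimate is $2\,dg/dz+2g(d-z)+g^2$, and its integral against $mh$ equals $\int g^2mh\ge0$. See \citet{brown1988} for the limits of such differential inequalities.

\section{Construction}
\label{sec:construction}

Theorem \ref{th:main} does not bound the number of points in a certificate. For the two classes below, six and four points suffice. Algorithm \ref{alg:patch} collects the steps.

\subsection{Rules that set a linear combination to zero}

For vectors $v,w$ and a scalar $a$, consider
\begin{equation}
\big\{a(e^{\theta'v}-1)+e^{\theta'w}\big\}^2\ge0.
\label{eq:square}
\end{equation}
Expanding the square gives the points $0,v,2v,w,w+v,2w$ with coefficients $a^2,-2a^2,a^2,-2a,2a,1$. We let the path to $w+v$ pass through $w$, and take the other paths to be straight.

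\begin{theorem}
\label{th:zero}
In either model, let $e$ be a unit vector such that $e'd=0$ a.e.\ on some ball, but not a.e.\ on $\cZ$. Then (\ref{eq:square}) yields a certificate for some $w$, some $a$, and some multiple $v$ of $e$.
\end{theorem}

The choices are simple to describe. The segment $[u,u+2v]$ is placed where $e'd$ vanishes, the segment $[u+w,u+w+v]$ is placed where it does not, and $|a|$ is taken large. Since (\ref{eq:square}) holds on all of $\R^p$, the domination does not rely on any restriction on $\theta$.

\subsection{Rules restricted to a convex set}

Let $Z\sim N(\theta,I_p)$, where $\Theta$ is closed and convex but is not an affine subspace. The MLE $d$ is the projection onto $\Theta$. At a relative boundary point choose a supporting inequality $e'\theta\le t$, with $e$ a unit vector parallel to the affine hull of $\Theta$. Choose $u_0$ in the relative interior of $\Theta$ with $0<t-e'u_0\le1/2$. For $\ell>0$ define
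\[
q_\ell(y):=\ell^{-3}\big(1-e^{\ell(y-t)}\big)\big(e^{\ell(y-t+1)}-1\big)^2.
\]
Then $q_\ell(e'\theta)$ is an exponential polynomial with points $x_j=j\ell e$, $j=0,\ldots,3$, and it is nonnegative on $\Theta$.

\begin{theorem}
\label{th:convex}
For every sufficiently small $\ell$, the polynomial $q_\ell(e'\theta)$ yields a certificate in which $U$ is a ball centered at $u_0$. The projection of the PATCH estimator onto $\Theta$ has strictly smaller risk than the MLE at every $\theta\in\Theta$.
\end{theorem}

\begin{algorithm}[t]
\KwIn{A rule $d$; points $x_k$, paths $\gamma_k$ and coefficients $c_k$ with $\sum_kc_ke^{\theta'x_k}\ge0$ on $\Theta$.}
Form $D$ and the reported moments $\rho_k(u)$\;
Choose a compact set $U$ of positive volume and $\tau>0$ such that (\ref{eq:C2}) holds on $U$\;
Choose a weight $\kappa$ supported on $U$, Lipschitz if the variance is unknown\;
Compute $J$ from (\ref{eq:J}), $g$ from (\ref{eq:g}) and $\varepsilon$ from (\ref{eq:eps})\;
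\KwRet{$d+\varepsilon g$}
\caption{Converting a violated moment inequality into a dominating estimator.}
\label{alg:patch}
\end{algorithm}

\section{Worked illustrations}
\label{sec:illustrations}

\subsection{The preliminary $F$ test (unknown variance)}

A normal linear model with $p$ restrictions under test reduces to Model U. The unrestricted coordinates are estimated by least squares whatever the outcome of the test, so under prediction loss they play no role. The preliminary test estimator is $\delta=X\,1\{|X|^2/S>\lambda\}$ with $\lambda>0$. Writing $b=\{\lambda/(1+\lambda)\}^{1/2}$, we have $d(z)=z\,1\{|z|>b\}$. Off the sphere $|z|=b$,
\[
D(z)=\nabla\log M(|z|),\qquad M(r):=\max\Big\{1,\Big(\frac{1-b^2}{1-r^2}\Big)^{N/2}\Big\}.
\]
Fix any unit vector $e$ and put
\begin{gather*}
\ell=\tfrac14\min(b,1-b),\qquad x_j=j\ell e\quad(j=0,\ldots,4),\qquad u_0=(b-\tfrac52\ell)e,\\
\kappa(u)=\big(1-4|u-u_0|/\ell\big)_+,\qquad M_-=M(b+\tfrac14\ell),\qquad M_+=M(b+\tfrac74\ell).
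\end{gather*}
Take the coefficients (\ref{eq:quartic}) with $a=M_+/(M_--1)$, and take $\tau=1/5$.

Let $|u-u_0|\le\ell/4$. The points $u+x_0$, $u+x_1$ and $u+x_2$ have norm less than $b$. The points $u+x_3$ and $u+x_4$ have norm between $b+\ell/4$ and $b+7\ell/4<1$. Therefore $\rho_0=\rho_1=\rho_2=1$ and $M_-\le\rho_3,\rho_4\le M_+$, so that
\[
\sum_jc_j\rho_j=\rho_4-2a(\rho_3-1)\le-M_+\le-\tfrac15\sum_j\rho_j.
\]
This is (\ref{eq:C2}), and (\ref{eq:C1}) holds because (\ref{eq:quartic}) is a square and $f_\theta$ is a mixture of exponentials. By Theorem \ref{th:patch}, the estimator $T\{d(Z)+\varepsilon g(Z)\}$ has strictly smaller risk than the preliminary test estimator at every $(\theta,\sigma)$. This holds for all $p\ge1$, all $n\ge1$, and every significance level in $(0,1)$.

\subsection{Variable selection, the lasso and isotonic regression}

Consider a normal linear model whose design has full column rank $p$, with $n\ge1$ residual degrees of freedom. Express the mean and the fitted values in an orthonormal basis of the column space. This gives Model U, and each regression coefficient is a multiple of $e'\theta$ for some unit vector $e$.

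Let $\delta$ be the least squares fit after selection by AIC, BIC, $C_p$, or a stepwise sequence of $F$ tests. Alternatively, let it be the lasso fit with penalty proportional to $\sqrt S$. Each of these rules is scale equivariant. Each satisfies $\delta'(X-\delta)\ge0$, by orthogonality for least squares and by the optimality conditions for the lasso, and so $|\delta|\le|X|$. Each is also a semialgebraic function of the data. It is therefore continuous almost everywhere, and the set where $e'd=0$ contains a ball whenever it has positive measure.

Theorem \ref{th:zero} thus applies as soon as some coefficient is estimated to be zero with probability strictly between $0$ and $1$. The PATCH estimator then has smaller prediction risk at every parameter value, and Remark 1 gives an improvement for squared error in the coefficients. When the variance is known, the same argument in Model K covers the lasso with any fixed positive penalty.

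Isotonic regression of $p\ge2$ means is the projection onto a polyhedral cone, so it has the same properties. It ties the first two means with probability strictly between $0$ and $1$. Taking $e\propto(1,-1,0,\ldots,0)'$ gives a dominating estimator, with known or unknown variance, whether or not the true means are ordered. If they are ordered, projecting that estimator back onto the cone preserves the improvement.

\section{Discussion}
\label{sec:discussion}

An estimator that is not generalized Bayes behaves as though it held posterior beliefs that no measure can represent. We have shown that this defect is always visible at finitely many points, and that it can be converted into a uniform reduction in risk.

The approach has three useful features. First, one formula covers estimators that had been studied separately, including the preliminary test estimator with one or two restrictions, where Stein shrinkage is of no help. Second, the characterization is exact, since generalized Bayes rules cannot be improved on a compact set and all other rules in our setting can. In particular, any improvement on an inadmissible generalized Bayes rule, such as the usual estimator of three or more normal means, must alter it outside every compact set. Third, an unknown variance is handled by the single substitution of $D$ for $d$.

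There are also limitations. First, the guaranteed reduction in risk is very small. We have not optimized the certificate or the step size, and our results resolve a question of dominance without recommending a change in practice. Second, a PATCH estimator is typically inadmissible itself, and we have not identified an admissible estimator that dominates the original rule. Third, with unknown variance we have treated only scale equivariant rules, so the lasso with a penalty that ignores the scale is covered only when the variance is known. Fourth, the construction integrates along paths in the sample space, and so it does not apply to discrete data.

\appendix
\section*{Supplementary Material}

\subsection*{Proof of Proposition \ref{prop:risk}}

In Model K, expand the square and use $\theta f_\theta=\nabla f_\theta$.

In Model U, substitute $x=tz$ and $s=t^2(1-|z|^2)$. The Jacobian is $2t^{p+1}$, so $(T,Z)$ has density $\zeta(\theta)h(z)t^{N-1}e^{t\theta'z-t^2/2}$ for a constant $\zeta(\theta)>0$. The loss changes by $t^2(2g'd+|g|^2)-2tg'\theta$. Integrating over $t$ shows that the left side of (\ref{eq:risk}) equals
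\[
\int h\big\{2g'(dF_\theta-\nabla f_\theta)+|g|^2F_\theta\big\}\,dz.
\]
Integration by parts in $t$ gives
\begin{equation}
F_\theta=Nf_\theta+z'\nabla f_\theta.
\label{eq:F}
\end{equation}
From (\ref{eq:g}) and the definition of $D$ we obtain $h\,d'g=D'J/N$, and hence $J=h\{g-(d'g)z\}$. This formula inverts (\ref{eq:g}), and both maps have locally bounded coefficients. Finally,
\[
hg'(dF_\theta-\nabla f_\theta)=Nh(d'g)f_\theta-h\{g-(d'g)z\}'\nabla f_\theta=J'(Df_\theta-\nabla f_\theta).\qquad\square
\]

\subsection*{Proof of Theorem \ref{th:patch}}

Fix $\theta\in\Theta$. Write $f=f_\theta$, $F=F_\theta$ and $\Lambda=\int\kappa(u)\sum_kf(u+x_k)\,du>0$. The field $J$ is bounded and vanishes outside $U+H$.

\medskip\noindent\textit{The linear term.}
For $u\in U$, the function $s\mapsto w_k(u,s)f(u+\gamma_k(s))$ is absolutely continuous. Its derivative is $-w_k\,\dot\gamma_k'(Df-\nabla f)$, with $Df-\nabla f$ evaluated at $u+\gamma_k(s)$. Thus
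\[
\int_0^1w_k(u,s)\,\dot\gamma_k(s)'(Df-\nabla f)\big(u+\gamma_k(s)\big)\,ds=\rho_k(u)f(u)-f(u+x_k).
\]
Substitute $z=u+\gamma_k(s)$ in each term of (\ref{eq:J}) and apply Fubini's theorem. By (\ref{eq:C1}) and (\ref{eq:C2}),
\[
\int J'(Df-\nabla f)\,dz=\int\kappa(u)\Big\{f(u)\sum_k(c_k+\tau)\rho_k(u)-\sum_k(c_k+\tau)f(u+x_k)\Big\}du\le-\tau\Lambda.
\]
In particular $J$ is not a.e.\ zero, so $W>0$.

\medskip\noindent\textit{The quadratic term.}
By the Cauchy--Schwarz inequality,
\begin{equation}
|J(z)|^2\le W\sum_kW_k\int_0^1\kappa\big(z-\gamma_k(s)\big)^2ds.
\label{eq:CS}
\end{equation}
Let $y\in H$. Since $f$ is positive and convex, $f(u+y)\le\sum_kf(u+x_k)$. In Model K this gives $\int\kappa(u)^2F(u+y)\,du\le\Lambda$. In Model U, we use (\ref{eq:F}), integration by parts and $|u+y|<1$ to get
\[
\int\kappa(u)^2F(u+y)\,du=\int\big\{(N-p)\kappa^2-2\kappa\,(u+y)'\nabla\kappa\big\}f(u+y)\,du\le\{n+2\,\mathrm{Lip}(\kappa)\}\Lambda.
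\]
Also $h|g|^2=|J|^2/h$ in Model K, and $h|g|^2\le(1+|D|/N)^2|J|^2/h$ in Model U. Combining these bounds with (\ref{eq:CS}) gives $\int h|g|^2F\,dz\le BW^2\Lambda$ in both models.

By (\ref{eq:risk}), the change in risk is at most $\zeta(\theta)\Lambda(-2\varepsilon\tau+\varepsilon^2BW^2)=-\varepsilon\tau\zeta(\theta)\Lambda$. \hfill$\square$

\subsection*{Proof of Proposition \ref{prop:poly}}

Write $P(\theta)=\sum_kc_ke^{\theta'x_k}$. The left side of (\ref{eq:C1}) equals $e^{\theta'u}P(\theta)$ in Model K. In Model U it equals $\int_0^\infty t^{N-1}e^{t\theta'u-t^2/2}P(t\theta)\,dt$, and $\Theta$ is a cone. So (\ref{eq:C1}) holds in both models.

For some $\tau>0$, the set
\[
G=\Big\{u:\ u+H\subset A,\ \sum_k(c_k+\tau)\rho_k(u)<0\Big\}
\]
has positive measure. In Model K, let $\kappa$ be the indicator of a compact subset of $G$ of positive measure.

In Model U, the discontinuities of $D$ form a null set. By Fubini's theorem, for almost every $u$ the point $u+\gamma_k(s)$ avoids that set for almost every $s$ and every $k$. At such a $u$, every $\rho_k$ is continuous by dominated convergence. Hence $G$ contains a closed ball, with center $u_0$ and radius $r$, say. Take $\kappa(u)=(1-|u-u_0|/r)_+$. \hfill$\square$

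\subsection*{Proof of Theorem \ref{th:main}}

We use the following consequence of positivity and convexity. If $V\subset\cZ$ is finite and $\conv V$ contains the closed ball of radius $r$ about $z$, then for every $\theta$
\begin{equation}
f_\theta(z)\le\sum_{y\in V}f_\theta(y),\qquad|\nabla f_\theta(z)|\le\frac1r\sum_{y\in V}f_\theta(y).
\label{eq:convex}
\end{equation}
The second bound follows from $f_\theta(z+r\omega)\ge f_\theta(z)+r\omega'\nabla f_\theta(z)$ for unit vectors $\omega$. Since $A$ is open and convex, one choice of $V\subset A$ and $r>0$ serves for all $z$ in a given compact subset of $A$.

\medskip\noindent\textbf{(b) implies (c).} This is Theorem \ref{th:patch}.

\medskip\noindent\textbf{(c) implies (a).} Suppose that (c) and (\ref{eq:bayes}) both hold. The right side of (\ref{eq:risk}) is continuous in $\theta$, so it is nonpositive on $\overline\Theta$. Integrate it with respect to $\mu$. The bounds (\ref{eq:convex}) justify both Fubini's theorem and the identity $\nabla m=\int\nabla f_\theta\,d\mu$. The linear term becomes $2\int J'(Dm-\nabla m)\,dz=0$. What remains is $\int h|g|^2(\int F_\theta\,d\mu)\,dz\le0$. Since $F_\theta>0$, this forces $g=0$ a.e., a contradiction.

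\medskip\noindent\textbf{(a) implies (b).} We assume that there is no certificate in $A$ and prove (\ref{eq:bayes}).

\medskip\noindent\textit{Step 1: $D$ is a gradient.}
Fix $x,y\in\R^p$. Take $x_1=y$ and $x_2=x_3=x$, with $\gamma_2$ straight and $\gamma_3$ passing through $y$. With coefficients $\pm(0,0,1,-1)$, the exponential polynomial is identically zero. Proposition \ref{prop:poly} then forces $\rho_2(u)=\rho_3(u)$ for almost every $u$ with $u+H\subset A$. That is, the integral of $D$ around the triangle with vertices $u$, $u+y$, $u+x$ vanishes for almost every such $u$.

Let $D_\eta$ be the convolution of $D$ with a smooth probability density supported in the ball of radius $\eta$. It is defined on the convex set $A_\eta$ of points whose closed $\eta$-ball lies in $A$. By Fubini's theorem, its integral around every triangle in $A_\eta$ is zero. Hence $D_\eta=\nabla\psi_\eta$, where $\psi_\eta$ is normalized to vanish at a fixed point of $A$.

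The functions $\psi_\eta$ are locally Lipschitz, uniformly in $\eta$. Along a sequence $\eta\to0$ they therefore converge locally uniformly to a locally Lipschitz function $\psi$. Since $D_\eta\to D$ locally in $L^1$, we have $\nabla\psi=D$ a.e. For the same reason, for each $x$,
\[
\psi(u+x)-\psi(u)=\int_0^1x'D(u+sx)\,ds\qquad\text{for a.e.\ }u\text{ with }u,\,u+x\in A.
\]
Put $m=e^\psi$. Then $m$ is continuous, and for straight paths $\rho_k(u)=m(u+x_k)/m(u)$ a.e.

\medskip\noindent\textit{Step 2: positivity.}
We claim that, for $z_0,\ldots,z_K\in A$,
\begin{equation}
\sum_kc_kf_\theta(z_k)\ge0\ \text{ on }\Theta\quad\Longrightarrow\quad\sum_kc_km(z_k)\ge0.
\label{eq:positive}
\end{equation}
Suppose instead that $\sum_kc_km(z_k)<0$. Choose a finite $V\subset A$ and $r>0$ such that $\conv V$ contains the closed ball of radius $3r$ about each $z_k$. Choose $\beta>0$ so small that
\[
\sum_kc_km(z_k)+\beta\sum_{y\in V}m(y)<0.
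\]
Let $|v|\le r$, with $v$ also small enough that $V+v\subset A$. Then $\conv(V+v)$ contains the closed $r$-ball about every point of the segments $[z_k,z_k+v]$. By (\ref{eq:convex}), for every $\theta\in\Theta$,
\[
\sum_kc_kf_\theta(z_k+v)\ge-\frac{|v|}{r}\Big(\sum_k|c_k|\Big)\sum_{y\in V}f_\theta(y+v).
\]
Now take the points $z_k-z_0$ with coefficients $c_k$, together with the points $y-z_0$, $y\in V$, with coefficient $\beta$. Use straight paths. By the last display, (\ref{eq:C1}) holds for all $u=z_0+v$ in a small ball. By the continuity of $m$, (\ref{eq:C2}) holds a.e.\ on a smaller ball for some $\tau>0$. With a Lipschitz weight on that ball we have a certificate in $A$, contrary to our assumption. This proves (\ref{eq:positive}).

\medskip\noindent\textit{Step 3: representation.}
We use Choquet's theorem on adapted spaces \citep[Theorem 1.8]{schmudgen2017}. Let $E$ be a linear space of continuous real functions on a locally compact Hausdorff space, and let $E_+$ be the set of its nonnegative members. Suppose that
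\begin{enumerate}
\item[(i)] $E=E_+-E_+$;
\item[(ii)] at each point some member of $E_+$ is positive;
\item[(iii)] for each $\phi\in E_+$ there is $\tilde\phi\in E_+$ such that, for every $\epsilon>0$, $\phi\le\epsilon\tilde\phi$ outside some compact set.
\end{enumerate}
The theorem states that every linear functional on $E$ that is nonnegative on $E_+$ is given by integration against a Radon measure.

Let $E$ be the span of the functions $\theta\mapsto f_\theta(z)$, $z\in A$, on $\overline\Theta$. The generators are strictly positive, which gives (i) and (ii). For (iii) it is enough to treat one generator. Let $e_1,\ldots,e_p$ be the coordinate vectors, take $r>0$ small, and put $s=r\max_i|\theta_i|$. In Model K,
\[
\sum_{i,\pm}f_\theta(z\pm re_i)\ge e^{s}f_\theta(z).
\]
In Model U, write $f_\theta(z)=\Psi(\theta'z)$, where $\Psi$ is increasing, log-convex and unbounded. If $\theta'z\ge0$, log-convexity gives $\Psi(\theta'z+s)\ge\Psi(\theta'z)\Psi(s)/\Psi(0)$. If $\theta'z<0$, monotonicity gives $\Psi(s)\ge\Psi(\theta'z)\Psi(s)/\Psi(0)$. In either case,
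\[
\sum_{i,\pm}\big\{f_\theta(z\pm re_i)+f_\theta(\pm re_i)\big\}\ge\frac{\Psi(s)}{\Psi(0)}f_\theta(z),
\]
and the left side belongs to $E$ because $0\in A$. Since $s\to\infty$ as $|\theta|\to\infty$, (iii) holds in both models.

Consider the map $\sum_kc_kf_\theta(z_k)\mapsto\sum_kc_km(z_k)$. Applying (\ref{eq:positive}) with both signs shows that it is well defined on $E$, and (\ref{eq:positive}) also shows that it is nonnegative on $E_+$. Hence $m(z)=\int f_\theta(z)\,\mu(d\theta)$ on $A$ for a measure $\mu$ on $\overline\Theta$, which is nonzero because $m>0$. Together with Step 1, this is (\ref{eq:bayes}). \hfill$\square$

\subsection*{Proof of Theorem \ref{th:zero}}

In both models, $e'D$ and $e'd$ vanish at the same points. Let $O$ be the union of all open balls in $\cZ$ on which $e'D=0$ a.e. By assumption, $O$ is neither empty nor all of $\cZ$, so it has a boundary point $z_*\in\cZ$. Write $\mathbb B(z,r)$ for an open ball. Choose $r>0$ with $\mathbb B(z_*,5r)\subset\cZ$. Then choose $u_0$ and $r_0>0$ with $\mathbb B(u_0,3r_0)\subset O\cap\mathbb B(z_*,r)$.

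Since $z_*\notin O$, there is a point $u_0+w\in\mathbb B(z_*,r)$ such that $e'D$ is not a.e.\ zero on $\mathbb B(u_0+w,r_0)$. Let $v=\ell e$ with $0<\ell<r_0$. For $u\in\mathbb B(u_0,r_0)$, all six points $u+x_k$ lie in $\mathbb B(z_*,4r)$. Put
\[
I(u)=\int_0^1v'D(u+w+sv)\,ds.
\]
As $\ell\to0$, $I/\ell$ converges to $e'D(\cdot+w)$ in $L^1(\mathbb B(u_0,r_0))$. We may therefore fix $\ell$ and $\eta>0$ such that $I\ge\eta$ on a subset of positive measure, or $I\le-\eta$ on such a subset.

Index the reported moments by their points. For almost every $u\in\mathbb B(u_0,r_0)$ we have $\rho_v=\rho_{2v}=1$ and $\rho_{w+v}=\rho_we^{I}$. Therefore
\[
\sum_kc_k\rho_k=2a\rho_w\big(e^{I}-1\big)+\rho_{2w}.
\]
Both $\rho_w$ and $\rho_{2w}$ are bounded away from zero and infinity on $\mathbb B(u_0,r_0)$. If $|a|$ is large and $a$ has the sign opposite to that of $I$ on the chosen subset, the sum is negative there. Proposition \ref{prop:poly} completes the certificate. \hfill$\square$

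\subsection*{Proof of Theorem \ref{th:convex}}

In a neighborhood of $u_0$ in $\R^p$, the projection onto $\Theta$ coincides with the projection onto its affine hull. Thus $e'd(z)=e'z$ there. For small $\ell$ and for $u$ near $u_0$, it follows that
\[
\rho_j(u)=\exp\big(j\ell\,e'u+j^2\ell^2/2\big)=\E\,e^{j\ell Y},\qquad Y\sim N(e'u,1).
\]
Hence $\sum_jc_j\rho_j(u)=\E\,q_\ell(Y)$. Take $u=u_0$ and put $\alpha=t-e'u_0\in(0,1/2]$. By dominated convergence,
\[
\lim_{\ell\to0}\E\,q_\ell(Y)=\E\big\{(t-Y)(Y-t+1)^2\big\}=\alpha\{1+(1-\alpha)^2\}-2(1-\alpha)<2\alpha-2(1-\alpha)\le0.
\]
So $\sum_jc_j\rho_j(u_0)<0$ for every sufficiently small $\ell$. By continuity, (\ref{eq:C2}) then holds on a ball about $u_0$ for some $\tau>0$. Condition (\ref{eq:C1}) holds because $q_\ell(e'\theta)\ge0$ on $\Theta$. Theorem \ref{th:patch} gives strict domination, and projecting an estimate onto the closed convex set $\Theta$ does not increase its distance from any $\theta\in\Theta$. \hfill$\square$

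\end{document}
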